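\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
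\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{On the Second Moment of the 3-Torsion in Class Groups of Quadratic Fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $h_3(D)$ be the order of the 3-torsion subgroup of the class group of the quadratic field of discriminant $D$. We prove that the mean value of $h_3(D)^2$ is $6$ for imaginary fields and $22/9$ for real fields, as predicted by Cohen and Lenstra. It follows that the class number is divisible by $3$ for at least $7/16$ of imaginary quadratic fields and at least $23/144$ of real ones.

\section{Introduction}

The heuristics of Cohen and Lenstra [CL] predict the distribution of the odd part of the class group of a quadratic field. Over rational function fields with large constant field much is known about them [EVW, LL]. Over $\Q$ the classical evidence is the theorem of Davenport and Heilbronn [DH], that the mean of $h_3(D)$ is $2$ for $D<0$ and $4/3$ for $D>0$.

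The next moment has been known only through upper bounds. Pointwise estimates for $h_3(D)$ [EV, CK] give one such bound, and Heath-Brown and Pierce [HP] proved $\sum_{|D|\le X}h_3(D)^2\ll X^{23/18+\epsilon}$. Recently Pagano has announced the bound $O(X)$ for imaginary fields. We know of this through [TK, Remark 7.1] and do not use it. Here we obtain the asymptotic formula, for both signs and with any finite set of local conditions.

The integer $h_3(D)^2$ counts pairs $(f,g)$ of classes of binary cubic forms of discriminant $D$. We write $g$ as the determinant of a pencil of $3\times3$ hermitian matrices whose commutator has characteristic polynomial $f$, both up to a scalar. Such pencils are representations of the Clifford algebra of $g$, studied in [Ha, VdB]. The pencil is an isotropic plane in a unimodular lattice of rank eight, and the lattice depends on the leading coefficient $N$ of $f$. (Cubic forms are also sorted by leading coefficient in [BHS].) A single lattice contains only a bounded number of the relevant planes, but the lattices equidistribute as $N$ grows, by the theorem of Einsiedler, Margulis, Mohammadi and Venkatesh [EMMV]. The combination of equidistribution, non-divergence and a mean value formula is in the manner of [EMM], and the constant comes from a Tamagawa number as in [BS].

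Section 2 collects the results we quote. Sections 3 and 4 set up the correspondence between pairs of forms and planes, first over fields and then integrally. In section 5 we use triality to bound the contribution of the cusps, and in section 6 we estimate the multiplicities which occur at primes whose square divides $D$. The main theorem is stated and proved in section 7, and section 8 applies it to the divisibility of class numbers.

\section{Preliminaries}

A \emph{form} is a binary cubic form $f=Nx^3+bx^2y+cxy^2+dy^3$, and a \emph{class} is an $\SL_2$-orbit. The \emph{translates} of $f$ are the forms $f(x+ry,y)$. We call $D\in\Z_p$ \emph{fundamental} if it is the discriminant of the maximal order of an \'etale quadratic $\Q_p$-algebra. For odd $p$ this means $p^2\nmid D$. We put $h_3(1)=1$ and
$$c_-=1,\qquad c_+=1/3.$$

\begin{theorem}[{[DH], [BV]}]\label{dh}
Among the quadratic fields with $\pm D>0$ and with prescribed completions at finitely many primes, the mean of $h_3(D)-1$ is $c_\pm$.
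\end{theorem}

Classes of forms correspond to oriented cubic rings; see [BST, BV]. We need the following standard consequences.

\begin{lemma}\label{forms}\quad
\begin{enumerate}
\item Let $D\in\Z_p$ be fundamental. If $\gamma\in\SL_2(\Q_p)$ and both $f$ and $f\circ\gamma$ are integral of discriminant $D$, then $\gamma\in\SL_2(\Z_p)$. The sum of $1/\#\Stab$ over the integral classes of discriminant $D$ is $1$. Over $\R$ there is one class of each discriminant $D\ne0$, and $1/\#\Stab=c_\pm$.
\item Let $D\neq1$ be a fundamental discriminant. The rational classes of discriminant $D$ form the group $H^1(\Q,\Z/3(\chi_D))$, with the reducible class as zero. The integral classes form a subgroup $\C_D$ of order $h_3(D)$.
\item The maximal order of an \'etale cubic $\Q_p$-algebra has $\ll(k+1)^{O(1)}p^{\lfloor k/3\rfloor}$ suborders of index $p^k$. If $D_0$ is fundamental, at most $O(1)^{\omega(q)+1}h_3(D_0)$ \'etale cubic $\Q$-algebras contain an order of discriminant $D_0q^2$.
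\end{enumerate}
\end{lemma}

\begin{proof}
A cubic ring of fundamental discriminant is maximal and not totally ramified. If $D$ is a square in $\Z_p$ there are three oriented such rings, each with three automorphisms. Otherwise there is one, with no nontrivial automorphism. This gives the $p$-adic part of (1), and the real part is elementary. Part (2) and the second half of (3) are class field theory. The first half of (3) is read off from the generating series $\zeta_K(s)\zeta(2s)\zeta(3s-1)/\zeta_K(2s)$ of [DW].
\end{proof}

Let $f_+$ and $f_-$ be the positive multiples of $x^3-3xy^2$ and $x^3+xy^2$ with discriminants $1$ and $-1$. A real form of discriminant $D\ne0$ is $f=|D|^{1/4}f_\pm\circ\gamma$ with $\gamma\in\SL_2(\R)$, and $|z|_f=|\gamma z|$ is a well defined norm on $\R^2$.

\begin{definition}
The \emph{skewness} of $f$ is $\sk(f)=\max\{|z|_f^{-1}:0\ne z\in\Z^2\}$.
\end{definition}

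Always $\sk(f)\gg1$. The zero class of $\C_D$ is represented by $y$ times the principal quadratic form, and has skewness $\asymp|D|^{1/4}$.

For a group $G$ over $\Q$ we write $[G]=G(\Q)\backslash G(\A)$. Adelic groups carry Tamagawa measure, so $[G]$ has volume one when $G$ is semisimple and simply connected.

\begin{theorem}[{[EMMV], Theorem 1.5}]\label{emmv}
Let $j:\tilde H\to G$ be a homomorphism with finite kernel between simply connected semisimple $\Q$-groups, whose image is a maximal connected subgroup over $\bar\Q$. Let $\Omega_0$ be a relatively compact neighborhood of $1$ in $G(\A)$. Let $\bx_i\in G(\A)$ be such that the measure of $\{h\in\tilde H(\A):\bx_i^{-1}j(h)\bx_i\in\Omega_0\}$ tends to zero. Then
$$\int_{[\tilde H]}F(j(h)\bx_i)\,dh\longrightarrow\int_{[G]}F\qquad\text{for all }F\in C_c([G]).$$
\end{theorem}

\begin{theorem}[{[KM], Theorem 5.2 and Proposition 3.2}]\label{km}
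Let $u(r)$ be a unipotent one-parameter subgroup of $\SL_8(\R)$, and let $L\subset\R^8$ be a lattice of covolume one. Suppose no proper nonzero subspace spanned by vectors of $L$ is $u$-invariant. Then the set of $r\ge0$ for which $u(r)L$ has a nonzero vector shorter than $\epsilon$ has upper density $O(\epsilon^\alpha)$. Here $\alpha>0$ and the implied constant are absolute.
\end{theorem}

The hypothesis of [KM] holds on all long intervals because only finitely many primitive sublattices have covolume less than one, and each of them has unbounded covolume along the flow.

\section{Isotropic Planes}

Let $\delta=\sqrt{-3}$ and $E=\Q(\delta)$, and let $\pr{\ ,\ }$ be the determinant pairing on columns of length two. Put
$$V=\{(s,m,u,w)\}=\Q\oplus\mathfrak{sl}_2(\Q)\oplus\Q^2\oplus\Q^2,\qquad Q=s^2+\det m+\pr{u,w}.$$
The lattice $\Lambda=\{s+m\in M_2(\Z),\ u,w\in\Z^2\}$ is split and unimodular. Let $G=\mathrm{Spin}(Q)$. For a nonzero scalar $N$ define
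$$\iota_N(s,m,u,w)=\begin{pmatrix}-2s&-\frac{\delta}{2N}\pr{\bar\eta,\cdot}\\ \eta&s+\delta m\end{pmatrix},\qquad \eta=u+N\delta w.$$
This identifies $V$ with the traceless $3\times3$ matrices which are self-adjoint for the hermitian form $\bar z_0z_0'-\frac{\delta}{2N}\pr{\bar z,z'}$. We have $\tr\iota_N^2=6Q$, and $P_N:=N\det\iota_N$ is
\begin{equation}\label{cubic}
P_N=\tfrac32\big(\pr{u,mu}+3N^2\pr{w,mw}\big)-Ns\big(2s^2-6\det m+3\pr{u,w}\big).
\end{equation}
We often regard vectors as matrices by means of $\iota_N$.

The projective unitary group $H_N$ of the hermitian form acts on $V$. Its fundamental group has odd order, so it lifts to a subgroup of $G$. Put $H=H_1$. The kernel of the simply connected cover $\tilde H\to H$ is the constant group $\Z/3$. Its dual $\mu_3$ has no nontrivial rational point and satisfies the Hasse principle, so $[H]$ has volume one by Ono's formula [On].

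Let $a(N)$ be the coroot of $G$ which fixes $s$, conjugates $m$ by $\mathrm{diag}(N,1)$, and multiplies $u$ and $w$ by $\mathrm{diag}(1,N^{-1})$ and $\mathrm{diag}(N,1)$ respectively. Then $\iota_N$ is the conjugate of $\iota_1\circ a(N)$ by $\mathrm{diag}(1,1,N)$. Hence $H_N=a(N)^{-1}Ha(N)$.

For $A,B\in V$ the matrix $C=\delta^{-1}[\iota_NA,\iota_NB]$ is again self-adjoint. Write $z\circ z'=z\pr{z',\cdot}+z'\pr{z,\cdot}$. Multiplying out gives
\begin{equation}\label{comm}
C=\begin{pmatrix}-\beta/N&-\frac{\delta}{2N}\pr{\bar\zeta,\cdot}\\ \zeta&\frac{\beta}{2N}+\delta n\end{pmatrix},
\end{equation}
where
\begin{align*}
\beta&=\pr{u_A,u_B}+3N^2\pr{w_A,w_B},\\
n&=[m_A,m_B]+\tfrac12(u_A\circ w_B-w_A\circ u_B),\\
\zeta&=\zeta_1+\delta\zeta_2=(m_A-\delta s_A)\eta_B-(m_B-\delta s_B)\eta_A.
\end{align*}
Therefore
\begin{multline}\label{charpoly}
N\det\big(x+\tfrac{\beta}{2N}-C\big)=(Nx+\tfrac32\beta)(x^2-3\det n)\\
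-3x\pr{\zeta_1,\zeta_2}-\tfrac32\big(\pr{\zeta_1,n\zeta_1}+3\pr{\zeta_2,n\zeta_2}\big).
\end{multline}
The useful feature of (\ref{cubic}) and (\ref{charpoly}) is that $N$ does not occur in a denominator on the right.

\begin{definition}
An \emph{isotropic pair} is a basis $(A,B)$ of a plane on which $Q$ vanishes. Let $f,g$ be forms, where $f$ has leading coefficient $N\ne0$. A \emph{presentation} of $(f,g)$ is an isotropic pair such that $g=P_N(xA+yB)$ and $f$ is a translate of $N\det(x-yC)$.
\end{definition}

For a presentation we have $(xA+yB)^3=g(x,y)/N$. Two $3\times3$ matrices over an algebraically closed field which satisfy such an identity generate the matrix algebra unless $g$ is a cube. Indeed an invariant subspace would give a subquotient of dimension one.

\begin{lemma}\label{torsor}
If $(f,g)$ has a presentation then $\disc f=\disc g$. Conversely, over a $\Z[1/6]$-algebra in which $N$ and $\disc f=\disc g$ are units, the presentations of $(f,g)$ form an $H_N$-torsor.
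\end{lemma}

\begin{proof}
The variety of isotropic pairs is irreducible, so for the first claim we may assume $\disc g\ne0$. Work over a strictly henselian ring, where $V=\mathfrak{sl}_3$ and $H_N=\mathrm{PGL}_3$. After dividing by $N$ and changing the basis of the plane, we may assume $\det(xA+yB)=x^3+y^3$. Conjugate $A$ to the diagonal matrix of cube roots of unity $a_1,a_2,a_3$.

The conditions $\tr B=\tr AB=\tr A^2B=0$ say that $B$ has zero diagonal. The conditions $\tr B^2=\tr AB^2=0$ say that $B_{ij}B_{ji}=ea_k$ for $\{i,j,k\}=\{1,2,3\}$ and some $e$. Put $r=B_{12}B_{23}B_{31}$ and $r'=B_{21}B_{32}B_{13}$. Then $rr'=e^3$, and the remaining condition is $r+r'=1$. Since $C_{ij}=(a_i-a_j)B_{ij}/\delta$, we find
$$\det(x-C)=x^3+3ex\pm(r-r'),$$
with a fixed sign. The discriminant is $-27(r+r')^2=\disc(x^3+y^3)$.

Conversely a polynomial $x^3+Ix+J$ of discriminant $-27$ determines $e,r,r'$ satisfying these relations. One of $r,r'$ is a unit, so $B$ exists and is unique up to a unique diagonal element of $\mathrm{PGL}_3$.
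\end{proof}

Let $\Y\subset\wedge^2V=\mathrm{Lie}\,G$ be the variety of bivectors $\xi=A\wedge B$ of isotropic pairs. It is the minimal nilpotent orbit and has dimension ten. The stabilizer of a point in $G$ is an extension of $\SL_2^3$ by a unipotent group.

Taking $N=1$, define $\pi(\xi)=(I,J)$ by $\det(x-C)=x^3+Ix+J$, and let $g_\xi$ be the class of $P_1(xA+yB)$. Let $U$ be the set of $(I,J)$ with nonzero discriminant and $\Y^\circ=\pi^{-1}U$. We also write $\pi(f)=(I,J)$ when $f/N$ is a translate of $x^3+Ixy^2+Jy^3$. A presentation of $(f,g)$ gives the point $\xi=a(N)(A\wedge B)$, with $\pi(\xi)=\pi(f)$ and $Ng_\xi=[g]$. Lemma \ref{torsor} now gives the following.

\begin{corollary}\label{orbits}
Let $f$ be a form over a field $K\supset\Q$ with $N\disc f\ne0$. The map $\xi\mapsto Ng_\xi$ is a bijection from the $H(K)$-orbits above $\pi(f)$ to the classes $g$ for which $(f,g)$ has a presentation over $K$. It preserves stabilizers.
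\end{corollary}

The space $(V,Q)$ carries Okubo's symmetric composition, whose automorphism group is $H$. The associated triality is an outer automorphism $\tau$ of $G$ of order three, defined over $\Q$, with fixed group $H$ [KMRT, \S\S34--36]. It preserves $\Y$. Its eigenspaces on $\wedge^2V$ are $\mathrm{Lie}\,H$ and two irreducible $H$-modules of dimension ten. If $\mathrm{Lie}\,H$ and one of these spanned a subalgebra, the latter module would be an abelian ideal, and would act by zero on the irreducible module $V$. So $H$ is a maximal connected subgroup of $G$.

\begin{lemma}\label{triality}\quad
\begin{enumerate}
\item We have $\pi\circ\tau=\pi$. After replacing $\tau$ by its inverse if necessary, $\tau$ acts on the rational orbits above $\pi(f)$ by $g\mapsto g+f$, the sum being that of classes.
\item There is $\sigma\in H(\Q)$ with $\tau(a(N))=\sigma a(N)\sigma^{-1}$ for all $N$.
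\end{enumerate}
\end{lemma}

\begin{proof}
The $H$-map $A\wedge B\mapsto C$ kills the two modules of dimension ten, so it is $\tau$-invariant. The sets $\{h\in H:h\xi=\tau\xi\}$ are torsors under the stabilizers, which are abelian. They descend to a torsor $\mathcal T$ on $U$ under the twist $\mathcal S$ of $\Z/3$ by $\sqrt{\disc}$, and $\tau$ translates classes by the fibre of $\mathcal T$.

Since $H^0(U_{\bar\Q},\mathcal S)=0$, the group $H^1(U,\mathcal S)$ injects into $H^1(U_{\bar\Q},\mathcal S)$. The latter has order three, because the braid group on three strings has nine homomorphisms to $S_3$ lifting the sign, permuted freely by $A_3$. It is generated by the torsor of roots of $x^3+Ix+J$, whose fibre at $\pi(f)$ is the class of $f$ up to sign. It remains to see that $\mathcal T$ is nontrivial.

A section would give an equivariant morphism $\xi\mapsto h(\xi)$ with $h(\xi)\xi=\tau\xi$. The element $h(\xi)$ has order dividing nine and centralizes $C$. In an eigenbasis of $C$ it is thus a constant diagonal element of $\mathrm{PGL}_3$, invariant under the monodromy group $S_3$. This forces $h(\xi)=1$. But then $\xi$ is a nilpotent element of $\mathrm{Lie}\,H$, so $C$ is nilpotent, which is false on $\Y^\circ$. This proves (1).

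For (2), consider the subgroup $\SL_2\subset H$ acting naturally on $m,u,w$. Its connected centralizer in $G$ is the copy $L$ of $\SL_2$ which takes linear combinations of $u$ and $w$. Thus $\tau$ preserves $L$. The maximal torus of $L$ which multiplies $u+\delta w$ by elements of norm one lies in $H$, and so is fixed by $\tau$. Hence $\tau$ acts on $L$ as conjugation by an element $\sigma$ of this torus with $\sigma^3=1$. This element is rational, because $E$ contains the cube roots of unity. Finally $a(N^2)$ is a product of cocharacters of $\SL_2$ and $L$.
\end{proof}

\section{Integral Presentations}

We begin with an explicit family.

\begin{lemma}\label{family}
For each place $v$ there is $\epsilon_v>0$, with $\epsilon_p=1$ for $p\ge5$, with the following property. Let $f=(Nx+by)(x^2-ey^2)$ over $\Q_v$, with $Nb\ne0$ and $|N^2e/b^2|<\epsilon_v$, and let $\disc g=\disc f$. Then $(f,g)$ has a presentation. It is bounded if $g,b,b^{-1}$ are bounded. It lies in $\Lambda_p$ if $v=p\ge5$, $g$ is integral and $b$ is a unit.
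\end{lemma}

\begin{proof}
Given a form $\phi$, viewed also as a symmetric trilinear form, define $m(z),W\in\mathfrak{sl}_2$ by
$$\pr{z',m(z)z''}=\phi(z,z',z''),\qquad\pr{z,Wz}=-\det m(z).$$
The vectors $Z(z)=(0,m(z),z,Wz)$ form an isotropic plane. Take $A=Z(te_1)$ and $B=Z(e_2)$. A binary cubic has no covariant of order one, so $\zeta=0$. Its covariants of degree five and order three are the multiples of $\phi\disc\phi$. So there are constants $c_i\in\Z[1/6]$ such that $(A,B)$ presents the pair
$$(Nx+\tfrac32\beta y)(x^2-e'y^2),\qquad\tfrac32(1+c_1N^2\disc\phi)\,\phi(tx,y),$$
where $\beta=t(1+c_2N^2\disc\phi)$ and $e'=c_3t^2\disc\phi$.

Put $t=br'$ and $\phi=r\,g(x/t,y)$. Let $\varepsilon=N^2\disc f/b^6$, which equals $4z(1-z)^2$ for $z=N^2e/b^2$. We obtain the desired $g$ and $b$ provided
$$\tfrac32r(1+c_1\varepsilon r^4r'^{-6})=1,\qquad\tfrac32r'(1+c_2\varepsilon r^4r'^{-6})=1.$$
For small $\varepsilon$ there is a solution near $(2/3,2/3)$, by the implicit function theorem or Hensel's lemma. Then $z'=N^2e'/b^2$ is small, and $4z'(1-z')^2=\varepsilon$ by Lemma \ref{torsor}. Hence $e'=e$.
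\end{proof}

\begin{proposition}\label{exist}
Let $\disc f=\disc g=D$ and $N\neq0$.
\begin{enumerate}
\item If $p\ge5$, $f$ and $g$ are integral and $p^2\nmid D$, then $(f,g)$ has a presentation in $\Lambda_p$.
\item If $v\in\{2,3,\infty\}$ and $f,g$ lie in a fixed compact set of forms of nonzero discriminant, then $(f,g)$ has a presentation in a fixed compact set of isotropic pairs.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) there are three cases.

\textbf{case 1)} $p\nmid ND$. Apply Lemma \ref{torsor} and Lang's theorem.

\textbf{case 2)} Either $p\mid N$ and $p\nmid b$, or $p\nmid N$ and $p\mid D$. By Hensel's lemma $f$ is a translate of $(Nx+b'y)(x^2-ey^2)$ with $b'$ a unit, $e$ integral and $p\mid Ne$. Apply Lemma \ref{family}.

\textbf{case 3)} $p\mid N$ and $p\mid b$. Then $D\equiv-4Nc^3\pmod{p^2}$, so $c$ is a unit and $\ord_pN=\ord_pD=1$. There is only one integral class of discriminant $D$, so it is enough to find an integral isotropic pair which gives $f$. Take
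$$A=\Big(0,\begin{pmatrix}0&r\\0&0\end{pmatrix},e_1,0\Big),\qquad B=\Big(s,\begin{pmatrix}s&0\\1&-s\end{pmatrix},\beta e_2,re_2\Big).$$
The polynomial (\ref{charpoly}) is
$$Nx^3+\tfrac32\beta x^2-\big(3s+\tfrac94Nr^2\big)x-\big(\tfrac32rs+\tfrac38\beta r^2\big).$$
Solving for $\beta$ and $s$ leaves the equation $d=\frac12cr-\frac14br^2+\frac98Nr^3$, which has a root $r\in\Z_p$ by Hensel's lemma.

For (2), suppose first that $|N|$ is small. Then $|b|$ is bounded below, since $|D|$ is. So $f$ is a translate of $(Nx+b'y)(x^2-ey^2)$ with $b',b'^{-1},e$ bounded, and Lemma \ref{family} applies.

In the remaining range $N$ lies in a compact subset of $\Q_v^\times$. The torsor of Lemma \ref{torsor} is smooth over its base, so it has a continuous local section through each of its $\Q_v$-points. It therefore suffices that each fibre have a point. For $v=2,3$ the algebra $E_v$ is a field and $H^1(\Q_v,H_N)$ is trivial. For $v=\infty$ a nontrivial torsor would yield an isotropic pair of hermitian matrices for a definite form, which is impossible. Finally a bounded set of presentations is relatively compact among isotropic pairs, because $|\disc g|$ is bounded below.
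\end{proof}

The Hasse principle holds for adjoint groups [PR, Chapter 6], so we obtain:

\begin{corollary}\label{global}
Let $f$ be an integral form with $N\ne0$ and fundamental discriminant $D\ne1$. Every $g\in\C_D$ comes from a unique $H(\Q)$-orbit in $\Y(\Q)$ above $\pi(f)$, and the stabilizers of this orbit are trivial.
\end{corollary}

We turn to uniqueness. Let $p\ge5$ and $\OO=\Z[\delta]\otimes\Z_p$. An \emph{$N$-lattice} is a lattice $h\Lambda_p$ with $h\in H_N(\Q_p)$. If $p\nmid N$ then $\Lambda_p=V\cap M_3(\OO)$, so an $N$-lattice is determined by the maximal order $hM_3(\OO)h^{-1}$.

If $\ord_pN=1$, let $\fA\subset M_3(\OO)$ be the order of matrices whose lower left block is divisible by $p$. With $\varpi=\sqrt p$ and $\Delta=\mathrm{diag}(\varpi,1,1)$, let $\fM=\Delta^{-1}M_3(\OO[\varpi])\Delta$. For each $N$-lattice $\Lambda'$ choose $h$ with $\Lambda'=h\Lambda_p$, and let $\fA',\fM'$ be the conjugates of these orders by $h$. Each of $\fM'$ and $hM_3(\OO)h^{-1}$ determines $\fA'$, since $\fA$ equals $\fM\cap M_3(E_p)$ and is also the intersection of $M_3(\OO)$ with its adjoint.

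\begin{lemma}\label{edge}
Suppose $\ord_pN=1$.
\begin{enumerate}
\item At most $p+1$ of the $N$-lattices have a given order $\fA'$, and at most one of them contains a given vector outside $\fA'$.
\item Let $f$ be integral with $p\mid b$, and let $(A,B)$ be a presentation of $(f,g)$ in $\Lambda'$. After a change of basis in $\SL_2(\Z_p)$ we have $B\in\fA'$. In any such basis $\varpi A,B\in\fM'$ and $x^2$ divides $g$ modulo $p$. If also $A\in\fA'$ then $g\equiv0\pmod p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\Lambda^-=V\cap\fA$ is the part of $\Lambda_p$ where $u\equiv0$. Its dual $\Lambda^+$ is given by the integrality of $s,m,\eta$. The coordinate $\eta$ identifies $\Lambda^+/\Lambda^-$ with $(\OO/p)^2$ and $\Lambda_p/\Lambda^-$ with $\F_p^2$. An element of $H_N(\Q_p)$ normalizing $\fA$ is represented by a unit of $\fA$, since the two blocks have different sizes. So it acts on $(\OO/p)^2$ by an $\OO$-linear map $\gamma$, which preserves $\pr{\bar\eta,\eta}$. Then $\bar\gamma=\gamma/\det\gamma$, and by Hilbert's Theorem 90 $\gamma$ is a scalar multiple of a matrix over $\F_p$. Thus $\gamma\F_p^2=r\F_p^2$ with $r\in(\OO/p)^\times/\F_p^\times$. There are at most $p+1$ such subspaces and any two meet in zero. This gives (1).

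For (2) we may take $\Lambda'=\Lambda_p$. The quantity $b^2-3Nc$ is invariant under translation, so (\ref{charpoly}) shows that $p\mid b$ if and only if $p\mid\beta$. Hence $u_A,u_B$ are dependent modulo $p$, and we can arrange $u_B\equiv0$. The rest follows from the definition of $\iota_N$ and from (\ref{cubic}).
\end{proof}

\begin{proposition}\label{unique}
Let $p\ge5$ and let $f$ be integral. Suppose that $p^2\nmid\disc f$, or that $p\mid N$ and $p\nmid b$. Then a presentation $(A,B)$ of $(f,g)$ lies in at most one $N$-lattice.
\end{proposition}

\begin{proof}
We may assume $A,B\in\Lambda_p$.

\textbf{case 1)} $p\nmid N$. The form $g$ is not a cube modulo $p$, so $A$ and $B$ generate any maximal order containing them.

\textbf{case 2)} $p\mid N$ and $p\nmid b$. As in the last proof $\beta$ is a unit, so $u_A,u_B$ are a basis modulo $p$. Polarizing $P_N$ and using $Q$ gives an $H_N$-equivariant product $Z\#Z'$ on $V$ which preserves every $N$-lattice. Modulo $p$ we have $P_N=\frac32\pr{u,mu}$. So, up to nonzero constants in each component,
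$$Z\#Z'\equiv(0,\ u\circ u',\ 0,\ mu'+m'u).$$
The products $A\#A$, $A\#B$, $B\#B$ and their products with $A,B$ therefore span the subspace $s=u=0$ modulo $p$. Together with $A,B$ they span a nondegenerate subspace of dimension seven. Thus every $N$-lattice containing $A,B$ contains a fixed unimodular lattice of rank seven. Only one unimodular lattice of rank eight does so.

\textbf{case 3)} $p\mid N$ and $p\mid b$. Here $\ord_pN=1$. Modulo $p$ the form $g$ has a double root and a simple root, so one basis serves in Lemma \ref{edge}(2) for all $\Lambda'$. The form $g(\varpi x,y)/N$ has reduction $rx^2y+r'y^3$ with $r\ne0$, which is not a cube. So $\varpi A$ and $B$ generate $\fM'$. Since $A\notin\fA'$, Lemma \ref{edge}(1) finishes the proof.
\end{proof}

Fix invariant volume forms over $\Q$ on $H$ and $\Y$. On $\Y^\circ$ the ratio of the second to the product of the first with $dI\,dJ$ is a unit on $U$, and so a constant times a power of the discriminant. The volume form of a nilpotent orbit of dimension ten has weight five under scaling, and so does $dI\,dJ$. The ratio is therefore constant, and we normalize it to be one. At each place we then have
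\begin{equation}\label{weyl}
\int_{\Y(\Q_v)}\Phi=\int_{U(\Q_v)}\ \sum_{\xi}\frac1{\#\Stab(\xi)}\int_{H(\Q_v)}\Phi(h^{-1}\xi)\,dh\ dI\,dJ,
\end{equation}
where $\xi$ runs over the orbits above $(I,J)$. We transport the measure to $H_N$ by conjugation.

Let $\Y(\Z_p)$ be the set of points of $\Y(\Q_p)$ which are primitive in $\wedge^2\Lambda_p$. Counting points modulo $p$ shows that its volume is $1+O(p^{-2})$. Let $\kappa_p(N)$ be the volume of the stabilizer of $\Lambda_p$ in $H_N(\Q_p)$. Then
$$m_p(\xi):=\kappa_p(N)^{-1}\vol\{h\in H(\Q_p):h^{-1}\xi\in a(N)\Y(\Z_p)\}$$
is the number of $N$-lattices in which $a(N)^{-1}\xi$ is primitive.

Let $p\ge5$ and $N\in\Z_p$. By (\ref{cubic}) and (\ref{charpoly}), $m_p(\xi)=0$ unless $Ng_\xi$ is an integral class and $\pi(\xi)=\pi(f)$ for an integral $f$ with leading coefficient $N$. When these two conditions hold, Propositions \ref{exist} and \ref{unique} and Lemma \ref{forms}(1) give
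\begin{equation}\label{one}
m_p(\xi)=1\quad\text{if }p^2\nmid\disc f.
\end{equation}
Primitivity is automatic here, since otherwise $p^6$ would divide the discriminant.

For any $p$ let $B_p(N)$ be the set of $\pi(f)$, where $f$ is integral with leading coefficient $N$ and fundamental discriminant. Let $\mu_p(N)$ be the density of such $(b,c,d)$ in $\Z_p^3$. By Lemma \ref{forms}(1), $\pi(f)$ determines $b$ modulo $3N$. Hence
\begin{equation}\label{base}
\vol B_p(N)=\mu_p(N)/|3N^3|_p.
\end{equation}

\begin{lemma}\label{volumes}\quad
\begin{enumerate}
\item For $p\ge5$ and $0\neq N\in\Z_p$, the ratio $\kappa_p(N)/|N|_p^3$ is bounded below and equals $1+O(1/p)$. If $p\nmid N$ it equals $1+O(p^{-2})$.
\item Let $v\in\{2,3,\infty\}$ and $|N|_v\ll1$. A fixed neighborhood of $1$ in $G(\Q_v)$ meets $H_N(\Q_v)$ in a set of measure $\gg|N|_v^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{weyl}), (\ref{one}) and Lemma \ref{forms}(1), the product $\kappa_p(N)\vol B_p(N)$ is the volume of the part of $\Y(\Z_p)$ where $p^2\nmid\disc P_N(xA+yB)$. Modulo $p$ this discriminant is a polynomial of bounded degree on a geometrically irreducible variety, and it takes a nonzero value by Proposition \ref{exist}. So the volume is bounded below and is $1+O(1/p)$. The same is true of $\mu_p(N)$, and (\ref{base}) gives the first claim. If $p\nmid N$ then $a(N)$ preserves $\Lambda_p$, so $\kappa_p(N)=\vol H(\Z_p)=1+O(p^{-2})$.

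For (2), identify $V$ with $\mathrm{Lie}\,H_N$ by $A\mapsto\delta^{-1}[A,\cdot\,]$. The Killing form is a fixed multiple of $Q$, so the induced measure on $V$ does not depend on $N$. By (\ref{comm}), the matrix of this operator on $V$ is polynomial in $N$ and linear in $s_A/N$, $m_A$, $u_A/N$, $w_A$. The set where these are small has volume $\asymp|N|_v^3$. The exponential map is injective on it, with Jacobian $\asymp1$.
\end{proof}

\section{Upper Bounds}

Give $V$ and $\wedge^2V$ the norms defined by $\Lambda$ at the finite places. At infinity use Euclidean norms, with $\Lambda$ of covolume one. Let $\|\cdot\|$ be the product of the local norms.

\begin{definition}
Let $\xi\in\Y(\Q)$ have underlying plane $\Pi\subset V$, and let $\bx\in G(\A)$. The \emph{height} of $\xi$ is $\|\bx^{-1}\xi\|$. We put
$$\sk_0(\xi,\bx)=\frac{\|\bx^{-1}\xi\|^{1/2}}{\min_{0\ne A\in\Pi}\|\bx^{-1}A\|},\qquad\sk_i(\xi,\bx)=\sk_0(\tau^i\xi,\tau^i\bx)\quad(i=1,2).$$
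For $t\ge1$ let $F_t(\bx)$ be the number of rational isotropic planes with height in $[t^{-2},t^2]$ and with all three $\sk_i\le t$.
\end{definition}

The expected size of $F_t$ is $t^{10}$. What we need is any exponent below twelve on average.

\begin{lemma}\label{flags}
$F_t(\bx)\ll_\epsilon t^{12+\epsilon}$, uniformly in $\bx$.
\end{lemma}

\begin{proof}
Fix a Borel subgroup $\mathsf B=\mathsf T\mathsf N$ of $G$. For a character $\chi$ of $\mathsf T$, let $e_\chi(\bx)$ be the value of $|\chi|^{-1}$ on the Iwasawa component of $\bx$. Let $\theta$ be the highest root and $\alpha_0,\alpha_1,\alpha_2$ the outer simple roots. The three twists of $V$ by powers of $\tau$ have highest weights $(\theta+\alpha_i)/2$.

Given $\xi$, choose a shortest vector in the plane of each $\tau^i\xi$. These three lines determine $\gamma\in\mathsf B(\Q)\backslash G(\Q)$, which in turn determines the plane. If $\xi$ has height $r^2$ and $t_i=\sk_i(\xi,\bx)$, then $e_\theta(\gamma\bx)\asymp r^2$ and $e_{\alpha_i}(\gamma\bx)\asymp t_i^{-2}\ll1$. The other eight positive roots have $e_\alpha(\gamma\bx)\asymp rt_0^{\pm1}t_1^{\pm1}t_2^{\pm1}$. We claim that
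\begin{equation}\label{twelve}
\prod_{\alpha>0}\max(1,e_\alpha(\gamma\bx))\ll t^{12}.
\end{equation}
Indeed the function $\sum_\pm\max(0,1\pm x_0\pm x_1\pm x_2)$ is convex on $[0,1]^3$, and its values at the vertices are $8$ and $10$. The root $\theta$ contributes at most $t^2$ more.

We may assume $\bx$ lies in a Siegel set, so that $e_\alpha(\bx)\ll1$ for $\alpha>0$. For $w$ in the Weyl group put $\lambda=-(1+\epsilon)w^{-1}\rho$, where $\rho$ is the half sum of the positive roots. Consider
$$S_w(\bx)=\sum_{\gamma}e_{\lambda+\rho}(\gamma\bx)^{-1},$$
the sum being over the Bruhat cell of $w^{-1}$. For $\mathsf n$ in a compact subset of $\mathsf N(\A)$ the element $\bx^{-1}\mathsf n\bx$ is bounded. So $S_w(\bx)$ is comparable to the average of $S_w(\mathsf n\bx)$ over $[\mathsf N]$.

We have $\pr{\lambda,\alpha^\vee}>1$ whenever $\alpha>0$ and $w\alpha<0$. By the Gindikin--Karpelevich formula [La] the average converges, and is a constant times $e_{w\lambda+\rho}(\bx)^{-1}=e_\rho(\bx)^\epsilon\ll1$. On the other hand $\rho-w^{-1}\rho$ is a sum of distinct positive roots. By (\ref{twelve}), each $\gamma$ in the cell which comes from a plane counted by $F_t$ contributes $\gg t^{-12-O(\epsilon)}$ to $S_w(\bx)$.
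\end{proof}

\begin{lemma}\label{average}
There is $\epsilon_0>0$ such that $\int_{[H]}F_t(h\bx)\,dh\ll t^{12-\epsilon_0}$, uniformly in $\bx$.
\end{lemma}

\begin{proof}
A point $\bx$ defines the lattice $L(\bx)=\bx_\infty^{-1}(V\cap\bx_{\rm fin}\hat\Lambda)$ in $V\otimes\R$. Let $u(r)$ be a nontrivial unipotent one-parameter subgroup of $H(\R)$. Since $H$ is simple and acts irreducibly on $V$, for almost every $h$ the group $h_\infty uh_\infty^{-1}$ preserves no proper nonzero rational subspace. Average along $u$ and apply Theorem \ref{km} and Fatou's lemma. This shows that the set of $h\in[H]$ for which $L(h\bx)$ has a nonzero vector shorter than $1/R$ has measure $O(R^{-\alpha})$.

For the other $h$, reduction theory shows that after moving $h\bx$ by $G(\Q)$ the heights differ from the standard ones by a factor $\ll R^{O(1)}$. There are $O(Y^{5+\epsilon})$ isotropic planes of standard height at most $Y$ [FMT]. With Lemma \ref{flags}, the integral is
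$$\ll R^{O(1)}t^{11}+R^{-\alpha}t^{12+\epsilon}.$$
Take $R$ to be a small power of $t$.
\end{proof}

From now on $\lambda=X^{1/4}$. Given $t\ge1$ and a positive integer $N\ll\lambda/t^3$, put
$$\nu=Nt^3/\lambda,\qquad\ba=\big(a(\nu)_\infty,\ a(N)_{\rm fin}\big)\in G(\A).$$

\begin{lemma}\label{compare}
Fix a compact set $\Omega\subset\Y(\A)$. Let $\xi$ be attached to $(f,g)$ by Corollary \ref{global}, with $|D|\asymp X$. Suppose $h\in H(\A)$ and $(h\ba)^{-1}\xi\in t^2\Omega$, where $t^2$ acts at the real place. Then $\sk_i(\xi,h\ba)\asymp\sk(g+if)$ for $i=0,1,2$.
\end{lemma}

\begin{proof}
Identify $\Pi$ with $\Q^2$ so that $\xi=e_1\wedge e_2$ and $NP_1|_\Pi$ is the integral form $g$. For $p$ outside a finite set depending on $\Omega$, the unit ball of $\|(h\ba)_p^{-1}\cdot\|$ on $\Q_p^2$ is a lattice of covolume one on which $g$ is integral. By Lemma \ref{forms}(1) it is $\Z_p^2$.

At each other prime, $(h\ba)^{-1}\xi=A\wedge B$ with $(A,B)$ in a compact set. In the corresponding basis $g$ becomes $P_N(xA+yB)$, which is bounded. Since $\SL_2$ acts properly on forms of nonzero discriminant, the change of basis is bounded. At infinity use the basis $tA,tB$, in which $g$ becomes $\lambda P_\nu(xA+yB)$. The norm there is thus comparable to $t|\cdot|_g$. This proves the case $i=0$.

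By Lemma \ref{triality}, $\tau^i\xi$ is attached to $(f,g+if)$ and $\tau^i(h\ba)=h\sigma^i\ba\sigma^{-i}$. So the other cases follow from the first, applied to $h\sigma^i$ and the compact set $\sigma^{-i}\tau^i\Omega$.
\end{proof}

A \emph{pointed form} is an integral form with $N>0$, taken up to integral translation. Let $\psi(N)=\prod_{p\mid N}(1+c_0/p)$, with $c_0$ a large absolute constant.

\begin{proposition}\label{upper}
Fix $N$ and $T\ge t\ge1$. Consider the pairs $(f,g)$ where $f$ is a pointed form with leading coefficient $N$, fundamental discriminant $D\ne1$, $|D|\asymp X$ and $|e_1|_f\asymp1/t$, and where $g\in\C_D$ has $\sk(g+if)\ll T$ for $i=0,1,2$. There are none unless $N\ll\lambda/t^3$, and their number is
$$\ll\psi(N)\,\lambda^3t^{-9}\,T^{12-\epsilon_0}.$$
\end{proposition}

\begin{proof}
The form $f$ is a real translate of $\lambda f_0(x/t,ty)$, with $f_0$ in a compact set of forms of nonzero discriminant. The leading coefficient of $f_0$ is $\nu$, so $\nu\ll1$.

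Attach $\xi$ to $(f,g)$. Distinct pairs give distinct orbits, by Lemma \ref{forms}(1). We have $\pi(t^{-2}\xi)=\pi(f_0)$, and there is one real orbit above this point. Apply Proposition \ref{exist} to $(f_0,f_0)$ at infinity and to $(f,g)$ at the primes, and then apply Lemma \ref{volumes}. We find that for a fixed compact $\Omega$, the set of $h\in H(\A)$ with $(h\ba)^{-1}\xi\in t^2\Omega$ has measure
$$\gg\nu^3N^{-3}/\psi(N)=t^9\lambda^{-3}/\psi(N).$$
By Lemma \ref{compare}, for such $h$ the plane of $\xi$ is counted by $F_{O(T)}(h\ba)$. For a given $h$, each plane carries $O(1)$ rational bivectors lying in $h\ba\,t^2\Omega$. Unfold the integral over $[H]$ and use Lemma \ref{average}.
\end{proof}

\begin{corollary}\label{cusp}
The number of subgroups $(\Z/3)^2\subset\C_D$ with $|D|\le X$ which contain a nonzero class of skewness at least $T$ is $O(XT^{-\epsilon_0})$. In particular $\sum_{|D|\le X}h_3(D)^2\ll X$.
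\end{corollary}

\begin{proof}
We may restrict $|D|$ to a dyadic range. Let $f$ be a nonzero class of the subgroup with the largest skewness, say $\asymp t$, and let $g$ be a class independent of $f$. As $f$ is irreducible, it has a representative with $N>0$ for which $e_1$ is a shortest vector. Apply Proposition \ref{upper} with both parameters equal to $t$, and sum over $N\ll\lambda/t^3$. Since $\psi$ has bounded mean, the result is $O(Xt^{-\epsilon_0})$. Now sum over dyadic $t$. The last claim follows with Theorem \ref{dh}, since $\C_D$ has $(h_3-1)(h_3-3)/48$ such subgroups.
\end{proof}

\section{Square Factors}

When $p^2$ divides the discriminant, $m_p(\xi)$ can exceed one. We need a bound good enough for the sieve. Throughout this section $p\ge5$.

\begin{lemma}\label{orders}
Let $K$ be a finite extension of $\Q_p$, with integers $\mathfrak o$, maximal ideal $\mathfrak p$ and $r$ residue classes. Let $A,B\in M_3(K)$ be such that $xA+yB$ has characteristic polynomial $T^3-g(x,y)$. Suppose $g$ has content $\mathfrak p^j$ and discriminant of valuation $\ell<\infty$. Then $A,B$ lie in $\ll(\ell+1)^{O(1)}r^j$ maximal orders.
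\end{lemma}

\begin{proof}
We may assume $A,B\in M_3(\mathfrak o)$. Over any field such a pair generates $M_3$ when $\disc g\ne0$. By the Nullstellensatz over $\Z[1/6]$, the order generated by $A,B$ therefore contains $\mathfrak p^{O(\ell)}M_3(\mathfrak o)$. So every stable lattice $L$ has a multiple between $\mathfrak p^{O(\ell)}\mathfrak o^3$ and $\mathfrak o^3$.

Choose an integral combination $Z$ of $A,B$ whose cube has valuation $j$. The ring $R=\mathfrak o[Z]$ has colength at most $j$ in its normalization $\tilde R$. There are $O((\ell+1)^3)$ possibilities for $\tilde RL$. Fix one and identify it with $\tilde R$.

Suppose $L$ has colength $i$ in $\tilde R$. It lies in no maximal ideal, so a proportion at least $1-3/r$ of its elements are units. The $R$-lattices of colength $i$ containing a given unit correspond, on dividing by that unit, to submodules of $\tilde R/R$ of length at most $j-i$. There are $O(r^{j-i})$ of these, since $\tilde R/R$ has two generators. Integrating over the units shows that the number of $L$ is $\ll r^ir^{j-i}$. Sum over $i\le j$.
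\end{proof}

Over $E_p$ or $E_p[\varpi]$ the resulting bound is $(\ell+1)^{O(1)}p^{2j}$, whether $p$ is split or inert.

\begin{proposition}\label{weights}
Let $f$ be integral over $\Z_p$ with nonzero discriminant, $p^2\nmid N$, and $k=\lfloor\frac12\ord_p\disc f\rfloor\ge1$. If $\pi(\xi)=\pi(f)$ then $m_p(\xi)\ll k^{O(1)}p^e$, where
\begin{enumerate}
\item $e=2\lfloor k/2\rfloor$ if $f\not\equiv0\pmod p$;
\item $e=2,4,4$ for $k=2,3,4$ and $e=k+2$ for $k\ge5$, if $f\equiv0\pmod p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We suppress factors $O(k^{O(1)})$. It suffices to count pairs consisting of a lattice $\Z_pA+\Z_pB$ with $A\wedge B=a(N)^{-1}\xi$ and an $N$-lattice $\Lambda'$ containing it. The form $g=P_N(xA+yB)$ is integral. By Lemma \ref{forms}(3), the number of rank two lattices for which $g$ has content $p^j$ is at most $p^{\lfloor(k-2j)/3\rfloor}$. Note that
\begin{equation}\label{floor}
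2j+\lfloor(k-2j)/3\rfloor\le2\lfloor k/2\rfloor\qquad(0\le 2j\le k).
\end{equation}
If $p\nmid N$ there are at most $p^{2j}$ choices of $\Lambda'$, by Lemma \ref{orders}. If $p\mid N$ and $p\nmid b$ there is at most one, by Proposition \ref{unique}. In both cases (\ref{floor}) suffices.

So assume $\ord_pN=1$ and $p\mid b$. Then $p\mid c$, because $\disc f\equiv-4Nc^3\pmod{p^2}$. If $f\not\equiv0$ then $\ord_p\disc f=2$, and only the first of the following cases can occur. We choose the basis as in Lemma \ref{edge}(2).

\textbf{case 1)} $g\not\equiv0\pmod p$. The multiple root of $g$ is unique, so one basis serves for all $\Lambda'$. Also $A\notin\fA'$, so $\fM'$ determines $\Lambda'$. The form $g(\varpi x,y)/N$ has content $1$ or $\varpi$, and content $\varpi$ forces $\ord_p\disc g\ge3$. Lemma \ref{orders}, applied to $\varpi A,B$, gives the total exponent $0$ if $f\not\equiv0$, and $2+\lfloor k/3\rfloor$ otherwise.

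\textbf{case 2)} $A,B\in\fA'$. The form $g/N$ has content $p^{j-1}$. There are at most $p^{2j-2}$ choices of $\fA'$, and $p+1$ lattices for each. Again (\ref{floor}) suffices.

\textbf{case 3)} $g\equiv0\pmod p$ and $A\notin\fA'$. The pair $pA,B$ lies in $\fA'$ and has the integral form $g'=g(px,y)/N$, whose discriminant has valuation $\ord_p\disc f+2$. Apply Lemma \ref{orders} and (\ref{floor}) with $k+1$ in place of $k$. There are at most $p^{2\lfloor(k+1)/2\rfloor}$ choices for the lattice spanned by $pA,B$ together with $\fA'$. The original rank two lattice, and then $\Lambda'$, is determined by the line of $pA$ modulo $p$, for which there are at most $p+1$ choices. If $k\le4$ the content of $g'$ divides $p^2$, while $p^3\mid g'(1,0)$. The line is then a root of the primitive part of $g'$, and there are at most three choices.

In each case the exponent is at most the stated one.
\end{proof}

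\section{The Second Moment}

\begin{theorem}[Main Theorem]\label{main}\quad\\
Let $\mathcal D$ be the set of discriminants of the quadratic fields with $\pm D>0$ and with prescribed completions at a finite, possibly empty, set of primes. Order $\mathcal D$ by $|D|$. Then the mean of $(h_3(D)-1)(h_3(D)-3)$ over $\mathcal D$ is $c_\pm^2$. Equivalently,
$$\lim_{X\to\infty}\frac{\sum_{D\in\mathcal D,\,|D|\le X}h_3(D)^2}{\#\{D\in\mathcal D:|D|\le X\}}=
\begin{cases}6&\text{for imaginary fields,}\\ 22/9&\text{for real fields.}\end{cases}$$
\end{theorem}

The two statements are equivalent by Theorem \ref{dh}. We will deduce the first from a weighted count of pointed forms. Let $\varphi(\nu,I,J)\ge0$ be continuous, with compact support in the region where $\nu>0$ and $\pm\disc(x^3+Ix+J)>0$. Write $\varphi_X(f)=\varphi(N/\lambda,\pi(f))$.

\begin{proposition}\label{pointed}
Summing over pointed forms with discriminant in $\mathcal D$,
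$$\sum_f\varphi_X(f)\big(h_3(\disc f)-3\big)=c_\pm\sum_f\varphi_X(f)+o(X).$$
\end{proposition}

\begin{proof}
Implied constants may depend on $\varphi$. On the support of $\varphi_X$ we have $N\asymp\lambda$, $|D|\asymp X$ and $|e_1|_f\asymp1$. So each class contributes $O(1)$ pointed forms, and $\sk(f)\ll1$. For large $X$ the class of $f$ in $\C_D$ is therefore nonzero, and $h_3(D)-3$ is the number of $g\in\C_D$ independent of $f$. We use the notation of section 5 with $t=1$.

\medskip
\textbf{Step 1) The leading coefficients.} Let $M$ be large, and let $S$ be the set of primes up to $M$. We assume $S$ contains the primes in the definition of $\mathcal D$. Call $N$ \emph{ordinary} if $\ord_pN\le M$ for $p\in S$ and $\ord_pN\le1$ for $p\notin S$. There are $O(\lambda/M)$ other $N\ll\lambda$, and by Cauchy--Schwarz the sum of $\psi$ over them is $O(\lambda M^{-1/2})$.

These $N$ contribute $O(X/M)$ to the right side. By Proposition \ref{upper} and Corollary \ref{cusp} they contribute $\ll X(T^{12}M^{-1/2}+T^{-\epsilon_0})$ to the left side, for any $T\ge1$. With $T=M^{1/48}$ both are negligible as $M\to\infty$. From now on $N$ is ordinary.

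\medskip
\textbf{Step 2) The test function.} For $p\in S$ include the local condition of $\mathcal D$ in the definitions of $B_p(N)$ and $\mu_p(N)$; formula (\ref{base}) still holds. Consider the set of $\xi\in\Y^\circ(\Q_p)$ such that $\pi(\xi)\in B_p(N)$ and $Ng_\xi$ is an integral class. It is open and closed, compact modulo $H(\Q_p)$, and depends only on $\ord_pN$. The action of $H(\Q_v)$ on $\Y^\circ(\Q_v)$ is proper by Lemma \ref{torsor}. So there is a locally constant, compactly supported $\Psi_p\ge0$ such that $\int\Psi_p(h^{-1}\xi)\,dh$ is the indicator function of this set.

Likewise choose $\Psi\in C_c(\Y^\circ(\R))$, $\Psi\ge0$, whose orbital integral is one above every $(I,J)$ occurring in the support of $\varphi$. Put $\Psi_\infty(\xi)=\varphi(\nu,\pi(\xi))\Psi(\xi)$. Define
$$\Phi_N(\xi)=\prod_{v\in S\cup\{\infty\}}\Psi_v(\ba_v\xi_v)\prod_{p\notin S}1_{\Y(\Z_p)}(\xi_p),\qquad\Theta_N(\bx)=\sum_{\xi\in\Y(\Q)}\Phi_N(\bx^{-1}\xi).$$
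For fixed $M$ the components $\ba_v$ with $v\in S\cup\{\infty\}$ are bounded. Hence the $\Phi_N$ have a common compact support and form a relatively compact family in the uniform norm.

Put $\kappa(N)=\prod_{p\notin S}\kappa_p(N)$. Unfolding gives
\begin{equation}\label{unfold}
\frac1{\kappa(N)}\int_{[H]}\Theta_N(h\ba)\,dh=\sum_\xi\frac{\varphi(\nu,\pi(\xi))}{\#\Stab(\xi)}\prod_{p\notin S}m_p(\xi),
\end{equation}
the sum being over the $H(\Q)$-orbits which satisfy the conditions at $S$. By strong approximation, each orbit which contributes has $\pi(\xi)=\pi(f)$ for a pointed form $f$ with leading coefficient $N$, and $Ng_\xi$ contains an integral form. Here $\disc f=D_0q^2$, where $D_0$ is fundamental and $q$ has no prime factor in $S$. By Corollary \ref{global} and (\ref{one}), the orbits with $q=1$ are exactly the pairs $(f,g)$ with $\disc f=D\in\mathcal D$ and $g\in\C_D$. Each has weight $\varphi_X(f)$.

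\medskip
\textbf{Step 3) The orbits with $q>1$.} Fix $D_0$ and $q$. By Lemma \ref{forms}(3) there are $O(1)^{\omega(q)}h_3(D_0)^2$ choices for the cubic algebra of $f$ and the rational class of $g$. Let $p^k$ exactly divide $q$. Up to a factor $O(k^{O(1)})$, there are at most $p^{\lfloor k/3\rfloor}$ choices for the ring of $f$ at $p$, and at most $p^{\lfloor(k-2)/3\rfloor}$ with $f\equiv0\pmod p$. Multiplying by the bounds of Proposition \ref{weights} gives $O(k^{O(1)}p^{d_k})$, where
$$d_k=\min(2k-2,\ 4k/3+2).$$
Also $\sum_{|D_0|\ll X/q^2}h_3(D_0)^2\ll X/q^2$ by Corollary \ref{cusp}. Since $\sum_{k\ge1}k^{O(1)}p^{d_k-2k}\ll p^{-2}$, these orbits contribute
$$\ll X\Big(\prod_{p>M}\big(1+O(p^{-2})\big)-1\Big)\ll X/M$$
to the sum of (\ref{unfold}) over $N$.

\medskip
\textbf{Step 4) Truncation.} Let $\chi_R\in C_c([G])$ take values in $[0,1]$ and equal one on the $R$-th set of an exhaustion by compact sets. Insert $\chi_R(h\ba)$ in the integral (\ref{unfold}). This can only lower the weight of an orbit.

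Consider an orbit with $q=1$, and an $h$ with $\Phi_N((h\ba)^{-1}\xi)\ne0$. The height of $\xi$ is $\asymp_M1$, and Lemma \ref{compare} applies. If $g$ is a multiple of $f$ then some $\sk_i$ is $\gg_MX^{1/4}$. In that case $\chi_R(h\ba)=0$ once $X$ is large.

On the other hand, suppose all $\sk(g+if)$ are at most $T$. In the notation of Lemma \ref{flags}, all $e_\alpha(\gamma h\ba)$ are then bounded above and below in terms of $M$ and $T$. So $h\ba$ lies in a compact subset of $[G]$, and $\chi_R(h\ba)=1$ once $R$ is large. The remaining independent pairs are controlled by Corollary \ref{cusp}. Thus for $R$ large in terms of $M,T$, and $X$ large in terms of $R$,
\begin{multline}\label{trunc}
\sum_N\frac1{\kappa(N)}\int_{[H]}(\chi_R\Theta_N)(h\ba)\,dh\\
=\sum_f\varphi_X(f)\big(h_3(\disc f)-3\big)+O(X/M+XT^{-\epsilon_0}).
\end{multline}

\medskip
\textbf{Step 5) Equidistribution.} The image of $\tilde H(\A)$ is normal in $H(\A)$, so the measure on $[H]$ is an average of the right translates of the measure on $[\tilde H]$ by elements $h'\in H(\A)$. Conjugation by $h'$ preserves the measure on $\tilde H(\A)$. By Lemma \ref{volumes}, the set in Theorem \ref{emmv} attached to $h'\ba$ has measure
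$$\ll_M\prod_{p\mid N,\ p\notin S}O(p^{-3}).$$
This tends to zero as $X\to\infty$, uniformly in $N$ and $h'$. The functions $\chi_R\Theta_N$ form a relatively compact family, so
$$\int_{[H]}(\chi_R\Theta_N)(h\ba)\,dh=\int_{[G]}\chi_R\Theta_N+o(1)$$
uniformly in $N$. The $\Theta_N$ have a common integrable majorant, so as $R\to\infty$ the integral on the right tends uniformly to
$$\int_{[G]}\Theta_N=\int_{\Y(\A)}\Phi_N.$$
This equality, which also gives the integrability, is Weil's mean value formula [We]. It applies because the stabilizer of a point of $\Y$ has trivial Galois cohomology and Tamagawa number one. Since $\sum_N\kappa(N)^{-1}\ll X$, these errors contribute $o(X)$ to (\ref{trunc}).

\medskip
\textbf{Step 6) The constant.} By (\ref{weyl}), Proposition \ref{exist} and Lemma \ref{forms}(1), we have $\int\Psi_p=\vol B_p(N)$ for $p\in S$ and $\int\Psi_\infty=c_\pm\int\varphi(\nu,I,J)\,dI\,dJ$. With (\ref{base}) this gives
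$$\frac1{\kappa(N)}\int_{\Y(\A)}\Phi_N=c_\pm\Big(3N^3\prod_{p\in S}\mu_p(N)\int\varphi(\nu,I,J)\,dI\,dJ\Big)\prod_{p\notin S}\frac{|N|_p^3\vol\Y(\Z_p)}{\kappa_p(N)}.$$
By Lemma \ref{volumes} the last product differs from one by $O(1/M)$ on average over $N$.

Now count the points $(b,c,d)$ with $0\le b<3N$. Up to $o(\lambda^3)$, the expression in parentheses is the sum of $\varphi_X(f)$ over the pointed forms with leading coefficient $N$ which satisfy the conditions at $S$. Those with $q>1$ contribute $O(X/M)$ in all, by the count in Step 3. Letting $X$, $R$, $T$ and $M$ tend to infinity, in that order, proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Up to real translation, a form $|D|^{1/4}f_\pm\circ\gamma$ is specified by $D$ and the vector $z=\gamma e_1$, taken modulo the stabilizer of $f_\pm$. Let $\varphi_1\ge0$ be continuous with compact support in $(0,\infty)$. Let $\varphi_2\ge0$ be continuous, invariant under the stabilizer and compactly supported in $\{f_\pm(z)>0\}$, with integral $\zeta(2)$. For $Y\ge1$ we may choose $\varphi$ so that
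$$\varphi_X(f)=\varphi_1(|D|/X)\,Y^{-2}\varphi_2(z/Y).$$
The sum of $\varphi_X$ over the pointed forms in one class is $\varphi_1(|D|/X)W_Y(f)$, where
$$W_Y(f)=Y^{-2}\sum_{z\in\Z^2\text{ primitive}}\varphi_2(\gamma z/Y).$$
A plane lattice of covolume one has $O(Y^2)$ primitive vectors of length $O(Y)$, so $W_Y\ll1$ uniformly. Moreover $W_Y\to1$ as $Y\to\infty$, uniformly on the classes with $\sk(f)\le T$. For large $X$ it vanishes on the zero class.

The nonzero classes with $\sk(f)>T$ contribute $O(XT^{-\epsilon_0})$ when counted with weight $h_3-3$, by Corollary \ref{cusp}. Counted with weight one they contribute $O(XT^{-2})$. Indeed those of skewness $\asymp t$ have representatives with $0\le b<3N\ll\lambda/t^3$, and then $c$ and $d$ lie in intervals of lengths $O(\lambda t)$ and $O(\lambda t^3)$.

Apply Proposition \ref{pointed} and let $X$, $Y$ and $T$ tend to infinity in turn. Since $\C_D$ has $h_3-1$ nonzero classes, we obtain
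$$\sum_{D\in\mathcal D}\varphi_1\Big(\frac{|D|}X\Big)(h_3-1)(h_3-3)=c_\pm\sum_{D\in\mathcal D}\varphi_1\Big(\frac{|D|}X\Big)(h_3-1)+o(X).$$
All terms are nonnegative, and those with $|D|\le\epsilon X$ contribute $O(\epsilon X)$ by Corollary \ref{cusp}. So we may approximate the indicator function of $(0,1]$ from above and below, and conclude by Theorem \ref{dh}.
\end{proof}

\section{Divisibility of Class Numbers}

Because $h_3(D)$ is a power of three, its first two moments already constrain its distribution closely.

\begin{corollary}
In any family $\mathcal D$ as in Theorem \ref{main}, the lower densities of the following sets are at least the values shown. The Cohen--Lenstra predictions are in parentheses.
\end{corollary}

\begin{center}
\begin{tabular}{| l | l | l |}
\hline
 & imaginary fields & real fields\\ \hline
$3$ divides the class number & $7/16=0.4375$ \ $(0.4399)$ & $23/144\approx0.1597$ \ $(0.1598)$\\ \hline
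the $3$-rank is exactly one & $5/12\approx0.4167$ \ $(0.4201)$ & $17/108\approx0.1574$ \ $(0.1575)$\\ \hline
\end{tabular}
\end{center}

\begin{proof}
On powers of three, $(h-3)(h-9)$ is nonnegative and equals $16$ at $h=1$. By Theorems \ref{dh} and \ref{main} its mean is $9$ for imaginary fields and $121/9$ for real fields. This gives the first row. Similarly $(h-1)(9-h)$ equals $12$ at $h=3$ and is otherwise at most zero. Its means are $5$ and $17/9$, which gives the second row.
\end{proof}

\section{References}

\noindent[BHS] M. Bhargava, J. Hanke, A. Shankar, \emph{The mean number of 2-torsion elements in the class groups of $n$-monogenized cubic fields}, arXiv:2010.15744.

\medskip\noindent[BS] M. Bhargava, A. Shankar, \emph{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. 181 (2015).

\medskip\noindent[BST] M. Bhargava, A. Shankar, J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013).

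\medskip\noindent[BV] M. Bhargava, I. Varma, \emph{The mean number of 3-torsion elements in the class groups and ideal groups of quadratic orders}, arXiv:1401.5875.

\medskip\noindent[CK] S. Chan, P. Koymans, \emph{A new pointwise bound for 3-torsion of class groups}, arXiv:2505.00611.

\medskip\noindent[CL] H. Cohen, H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984.

\medskip\noindent[DH] H. Davenport, H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A 322 (1971).

\medskip\noindent[DW] B. Datskovsky, D. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms II: Local theory}, J. Reine Angew. Math. 367 (1986).

\medskip\noindent[EMM] A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

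\medskip\noindent[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020), arXiv:1503.05884.

\medskip\noindent[EV] J. Ellenberg, A. Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007).

\medskip\noindent[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\medskip\noindent[FMT] J. Franke, Yu. Manin, Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989).

\medskip\noindent[Ha] D. Haile, \emph{On the Clifford algebra of a binary cubic form}, Amer. J. Math. 106 (1984).

\medskip\noindent[HP] D. R. Heath-Brown, L. Pierce, \emph{Averages and moments associated to class numbers of imaginary quadratic fields}, arXiv:1409.3177.

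\medskip\noindent[KM] D. Kleinbock, G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\medskip\noindent[KMRT] M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.

\medskip\noindent[La] R. Langlands, \emph{Euler products}, Yale University Press, 1971.

\medskip\noindent[LL] A. Landesman, I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, preprint, 2024.

\medskip\noindent[On] T. Ono, \emph{On the relative theory of Tamagawa numbers}, Ann. of Math. 82 (1965).

\medskip\noindent[PR] V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\medskip\noindent[TK] \emph{Real quadratic fields whose tame kernel has order divisible by a given prime}, arXiv:2612.43747.

\medskip\noindent[VdB] M. Van den Bergh, \emph{Linearisations of binary and ternary forms}, J. Algebra 109 (1987).

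\medskip\noindent[We] A. Weil, \emph{Adeles and algebraic groups}, Progress in Math. 23, Birkh\"auser, 1982.

\end{document}
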